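\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hN}{\widehat{N}}

\begin{document}
\title[$\cZ$-compactifiability and pseudo-collarability]{$\cZ$-compactifiability and pseudo-collarability are independent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$ we construct a closed aspherical manifold whose universal cover is $\cZ$-compactifiable but not pseudo-collarable, and a contractible open manifold which is pseudo-collarable and satisfies the Chapman--Siebenmann conditions but has no $\cZ$-compactification.
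\end{abstract}
\maketitle

\section{Introduction}

A manifold is called \emph{completable} when it can be obtained from a compact manifold by deleting a closed subset of the boundary. Building on \cite{Sie65}, \cite{Tuc74} and \cite{O'B83}, Gu and Guilbault determined which manifolds have this form.

\begin{theorem}[\cite{GG20}]\label{Th: completion}
For $n\neq 4,5$, the completable $n$-manifolds $M$ are those for which
\begin{enumerate}
\item\label{tame} $M$ is inward tame,
\item\label{stable} $M$ is peripherally $\pi_1$-stable at infinity,
\item\label{wall} the Wall obstruction $\sigma_\infty(M)$ vanishes, and
\item\label{torsion} the Whitehead obstruction $\tau_\infty(M)$ vanishes.
\end{enumerate}
\end{theorem}

Many natural manifolds, among them the exotic universal covers of Davis \cite{Dav83}, violate Condition (\ref{stable}). Two weaker notions are used to study them. The first is due to Guilbault \cite{Gui00}. A clean neighborhood of infinity $N$ is a \emph{homotopy collar} if the inclusion of its frontier into $N$ is a homotopy equivalence, and $M$ is \emph{pseudo-collarable} if it has arbitrarily small homotopy collars. In dimensions at least $6$ such manifolds were characterized in \cite{GT06} and \cite{Gu20}. The second notion is that of a \emph{$\cZ$-compactification}: a compact metric ANR $\widehat M=M\sqcup Z$, with $Z$ closed, such that $U\backslash Z\hookrightarrow U$ is a homotopy equivalence for all open $U\subseteq\widehat M$. This paper is about the relation between the two notions.

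\begin{question}[\cite{GT03}]\label{Q: open}
Is there an open manifold that has a $\cZ$-compactification and is not pseudo-collarable?
\end{question}

The main theorem of Gu's paper \cite{Gu22} gives examples in all dimensions $n\geq 4$ if noncompact boundary is allowed. More recently, Gu \cite[Thm.~1.3]{Gu26} answered Question \ref{Q: open} for $n\geq 6$ by compactifying manifolds constructed in \cite{GT03}. That argument uses high-dimensional handle theory and does not cover $n=4,5$. The open manifolds of most interest in geometric group theory are the subject of another question, repeated in \cite[Question 1.1]{Gu26}.

\begin{question}[\cite{Gui16}]\label{Q: cover}
Must the universal cover of a closed aspherical manifold be pseudo-collarable?
\end{question}

Our first theorem extends the answer to Question \ref{Q: open} to all $n\geq4$, with examples that also answer Question \ref{Q: cover} in the negative.

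\begin{theorem}\label{Th: main one}
For every $n\geq 4$ there is a closed aspherical $n$-manifold whose universal cover is $\cZ$-compactifiable but not pseudo-collarable.
\end{theorem}

We turn to the opposite implication. Chapman and Siebenmann \cite{CS76} proved that Conditions (\ref{tame}), (\ref{wall}) and (\ref{torsion}) characterize the $\cZ$-compactifiable Hilbert cube manifolds. The conditions are necessary for finite-dimensional manifolds too. They are not sufficient for polyhedra \cite{Gui01}, but for a manifold $M$ of dimension at least $5$ they imply that $M\times[0,1]$ is $\cZ$-compactifiable \cite[Thm.~1.2]{GG20}. The remaining problem appears in \cite[Section 5]{GT03}, \cite[Question 1]{Gu22} and \cite[Question 1.2]{Gu26}. Its second part is \cite[Question 2]{Gu20}.

\begin{question}\label{Q: CS}
Does a manifold satisfying Conditions (\ref{tame}), (\ref{wall}) and (\ref{torsion}) have a $\cZ$-compactification? Does it have one if it is also pseudo-collarable?
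\end{question}

The answer to both parts is no.

\begin{theorem}\label{Th: main two}
For every $n\geq 4$ there is a contractible open $n$-manifold $M$ which is pseudo-collarable, and is inward tame with $\sigma_\infty(M)=0$ and $\tau_\infty(M)=0$, but which admits no $\cZ$-compactification.
\end{theorem}

\begin{remark}
The range of dimensions in both theorems is optimal. Either property implies inward tameness, and inward tame manifolds of dimension at most $3$ are completable (\cite{Tuc74}, \cite{GG20}), so they have both properties.
\end{remark}

\begin{remark}
A complete CAT(0) metric on a manifold yields a $\cZ$-compactification by adding the visual boundary (see \cite{AG99}). So the manifolds of Theorem \ref{Th: main two} carry no such metric, which gives a negative answer to \cite[Question 3]{AF15}. We do not know whether a manifold as in Theorem \ref{Th: main two} can cover a closed manifold, and we do not offer a corrected characterization of $\cZ$-compactifiability.
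\end{remark}

Both families are assembled from compact manifolds that are homotopy equivalent to a circle and have complicated boundary. We build these by adapting a construction of Lickorish \cite{Lic03,Lic04}. For Theorem \ref{Th: main one} we feed one of them into the reflection group trick of Davis. The tower of Baumslag--Solitar groups that appears at infinity, and the use of hypoabelian groups to rule out pseudo-collars, come from \cite{GT03}. As in \cite{Gu22}, we compactify a manifold with boundary by adding points at its ends. For Theorem \ref{Th: main two} we glue infinitely many homotopy circles along parallel curves. A $\cZ$-boundary is then shown to bound the number of generators of a certain $\QQ[\xi]$-module, while each homotopy circle forces one more generator. These examples were suggested by the work of Daverman and Tinsley \cite{DT94} on perfect groups that have no nontrivial finitely generated perfect subgroup.

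The paper is arranged as follows. Sections \ref{Section: conventions} and \ref{Section: ends} fix notation and collect what we need about homotopy collars and $\cZ$-boundaries. The homotopy circles are constructed in \S\ref{Section: circles}. Theorem \ref{Th: main one} is proved in \S\ref{Section: one} and Theorem \ref{Th: main two} in \S\ref{Section: two}; these two sections are independent of each other.

\section{Conventions and notations}\label{Section: conventions}

The manifolds we construct are PL; smooth pieces are triangulated without comment. We write $\partial V$ and $\inte V$ for the boundary and interior of a manifold $V$. For every open $U\subseteq V$, the inclusion $U\cap\inte V\hookrightarrow U$ is a homotopy equivalence. A \emph{clean neighborhood of infinity} is a codimension $0$ submanifold, closed as a subset, whose frontier is bicollared and whose complement has compact closure.

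Our commutator is $[u,v]=u^{-1}v^{-1}uv$, so the relation $u=[u,v]$ says that $v^{-1}uv=u^2$. The terms of the derived and lower central series of $G$ are denoted $D^kG$ and $\gamma_kG$, where $D^0G=\gamma_1G=G$. Recall that $D^kG\subseteq\gamma_{2^k}G$. A group is \emph{hypoabelian} if its only perfect subgroup is trivial. When a group has a distinguished generator $t$, we put
\[
y_k=t^kyt^{-k}\qquad(k\in\ZZ)
\]
for each of the other generators $y$. Singular homology is denoted by $H_*$ and \v{C}ech cohomology by $\check H^*$.

\section{Ends, perfect kernels, and $\cZ$-boundaries}\label{Section: ends}

\subsection{Homotopy collars}
Let $M$ be a one-ended open manifold, for instance a contractible one of dimension at least $2$. A homotopy collar in $M$ has no compact component, as one sees from top-dimensional homology mod $2$. It is therefore connected. The next lemma is well known \cite{Gui00}.

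\begin{lemma}\label{Lemma: perfect}
If $N$ and $N'\subseteq\inte N$ are homotopy collars in $M$, then $\pi_1(N')\to\pi_1(N)$ is surjective with perfect kernel.
\end{lemma}
\begin{proof}
Put $W=\overline{N\backslash N'}$. Since $N'$ deformation retracts onto $\partial N'$, the inclusions $\partial N\hookrightarrow W\hookrightarrow N$ are homotopy equivalences. By duality in the universal cover $\widetilde W$, the preimage of $\partial N'$ has the same integral homology as $\widetilde W$. In particular it is connected and has trivial first homology.
\end{proof}

Suppose that $N_0\supseteq N_1\supseteq\cdots$ is a cofinal sequence of homotopy collars. Each $N_i$ has finite homotopy type, so Conditions (\ref{tame}) and (\ref{wall}) hold. The class $\tau_\infty(M)\in\varprojlim^1\operatorname{Wh}(\pi_1(N_i))$ is represented by the torsions of the inclusions $\partial N_i\hookrightarrow\overline{N_i\backslash N_{i+1}}$; see \cite{CS76} and \cite{GG20}. Thus Condition (\ref{torsion}) holds if these inclusions are simple homotopy equivalences.

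\subsection{$\cZ$-boundaries}
We recognize $\cZ$-compactifications by the following criterion.

\begin{lemma}[{\cite[Prop.~2.1]{BM91}}]\label{Lemma: BM}
Let $Z$ be a closed, nowhere dense subset of a finite-dimensional compact metric space $\widehat M$, and suppose that $M=\widehat M\backslash Z$ is an ANR. Assume that for every $k\geq0$, every neighborhood $U$ of a point $z\in Z$ contains a neighborhood $U'$ of $z$ such that all maps $S^k\to U'\backslash Z$ are null-homotopic in $U\backslash Z$. Then $\widehat M$ is a $\cZ$-compactification of $M$.
\end{lemma}

Being an ANR and being a $\cZ$-set are local properties. Hence if $M\sqcup Z$ is a $\cZ$-compactification and $N$ is a clean neighborhood of infinity, then $\hN=N\sqcup Z$ is a $\cZ$-compactification of $N$. Since $N\hookrightarrow\hN$ is a homotopy equivalence, every finite covering of $N$ extends over $\hN$. We conclude:

\begin{lemma}\label{Lemma: inherit}
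$\cZ$-compactifiability passes to clean neighborhoods of infinity and to their finite covers.
\end{lemma}

The $\cZ$-boundary of an open manifold is a homology manifold (compare \cite{BM91} and \cite{AG99}). We need only the following part of this fact, and we include a proof.

\begin{lemma}\label{Lemma: clc}
Let $\hN=N\sqcup Z$ be a $\cZ$-compactification of an orientable $n$-manifold with compact boundary. Then $Z$ is locally path connected. Moreover, each neighborhood $O^+$ of a point $z$ in $Z$ contains a neighborhood $O$ of $z$ for which $\check H^1(O^+;\QQ)\to\check H^1(O;\QQ)$ is zero.
\end{lemma}
\begin{proof}
All coefficients are rational. Let $Q_r$ be the closed ball of radius $r$ about $z$ in $\hN$, and let $Z_r=Q_r\cap Z$. We consider only radii for which $Q_r$ misses $\partial N$.

An open subset of $\hN$ has the homotopy type of a CW complex, so the inclusion of a compact set into it factors up to homotopy through a finite complex. Hence, for $r<r'$, the maps
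\[
\check H^q(Q_{r'})\to\check H^q(Q_r)\quad\text{and}\quad H_q(\hN\backslash Q_{r'})\to H_q(\hN\backslash Q_r)
\]
have finite rank. As $H_*(\hN)$ is finite-dimensional, $H_q(\hN,\hN\backslash Q_{r'})\to H_q(\hN,\hN\backslash Q_r)$ has finite rank as well. Alexander duality for the closed subset $Q_r\backslash Z$ of $\inte N$ \cite[Section 6.9]{Spa66}, followed by the $\cZ$-set property, gives isomorphisms
\[
\check H^{q+1}(Q_r,Z_r)\cong H_{n-q-1}(\inte N,\inte N\backslash Q_r)\cong H_{n-q-1}(\hN,\hN\backslash Q_r)
\]
that are natural in $r$. So both outer terms of the exact sequence
\[
\check H^q(Q_r)\to\check H^q(Z_r)\to\check H^{q+1}(Q_r,Z_r)
\]
have restriction maps of finite rank. A diagram chase through an intermediate radius shows that $\check H^q(Z_{r'})\to\check H^q(Z_r)$ has finite rank for $r<r'$.

The sets $Z_r$ intersect in $\{z\}$. By continuity of \v{C}ech cohomology, each reduced class on $Z_{r'}$ vanishes on some $Z_r$. By finiteness of the rank, a single $r>0$ works for all classes of degree $q$. For $q=1$ this is the second assertion. For $q=0$ it says that $Z_r$ lies in the component of $z$ in the compactum $Z_{r'}$. As this holds at every point, $Z$ is locally connected, and a locally connected compact metric space is locally path connected.
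\end{proof}

\section{Homotopy circles with prescribed boundary groups}\label{Section: circles}

\begin{definition}
A presentation
\[
A=\langle t,y^{(1)},\dots,y^{(r)}\mid R_1,\dots,R_r\rangle
\]
is \emph{admissible} if each $R_i$ is a word in the letters $y^{(j)}_k$ in which $y^{(i)}_0$ has exponent sum $1$ and every other letter has exponent sum $0$. We write $\phi:A\to\ZZ$ for the homomorphism with $\phi(t)=1$ and $\phi(y^{(j)})=0$.
\end{definition}

The kernel of $\phi$ is presented by the generators $y_k^{(j)}$ and all shifts of the relators $R_i$.

\begin{proposition}\label{Prop: circle}
Let $A$ have an admissible presentation and let $n\geq4$. There are a compact orientable $n$-manifold $X\simeq S^1$ with connected boundary and an epimorphism $\rho:\pi_1(\partial X)\to A$ such that $\phi\rho$ is the homomorphism $\pi_1(\partial X)\to\pi_1(X)=\ZZ$ induced by inclusion.
\end{proposition}

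\subsection{Four-dimensional examples}
We carry out in $S^1\times S^2$ what Lickorish \cite{Lic03,Lic04} does in $S^3$.

\begin{proof}[Proof of Proposition \ref{Prop: circle} for $n=4$]
Choose $2r$ disjoint oriented disks $D^{(1)},\dots,D^{(r)}$, $\Delta^{(1)},\dots,\Delta^{(r)}$ inside a $3$-ball in $\Sigma=S^1\times S^2$. The lifts of this ball to $\RR\times S^2$ are indexed by $\ZZ$, and we label the lifts of the disks accordingly by $D^{(i)}_k$ and $\Delta^{(j)}_k$.

For each occurrence of a letter $(y^{(j)}_k)^e$, $e=\pm1$, in $R_i$, choose an arc from $\partial D^{(i)}$ to $\partial\Delta^{(j)}$ that lifts to an arc from $\partial D^{(i)}_0$ to $\partial\Delta^{(j)}_k$. Take these arcs disjoint, with interiors missing the disks. Place their initial points around $\partial D^{(i)}$ in the order in which the letters occur in $R_i$. The order of the terminal points around $\partial\Delta^{(j)}$ is arbitrary and will be fixed below. Push a thin finger of $D^{(i)}$ along each arc and hook its tip around $\partial\Delta^{(j)}$, forming a clasp of sign $e$. The new disks $D^{(i)}$ are still embedded and pairwise disjoint. Each clasp contributes one point to $\partial D^{(i)}_0\cap\Delta^{(j)}_k$ and one point to $\partial\Delta^{(j)}_0\cap D^{(i)}_{-k}$, both of sign $e$.

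The group $\pi_1(\Sigma\backslash\bigcup\partial\Delta^{(j)})$ is free on $t$ and meridians $y^{(1)},\dots,y^{(r)}$. The word of a loop that lifts to a closed loop is read off from the successive crossings of that lift with the disks $\Delta^{(j)}_k$. Thus $\partial D^{(i)}$ represents $R_i$. In the same way $\pi_1(\Sigma\backslash\bigcup\partial D^{(i)})$ is free on $t$ and meridians $u^{(1)},\dots,u^{(r)}$. In this group $\partial\Delta^{(j)}$ represents a product of letters $(u^{(i)}_{-k})^e$, one for each clasp on $\Delta^{(j)}$. By admissibility these letters consist of one $u_0^{(j)}$ and a collection of inverse pairs. We order the terminal points so that the members of each pair are adjacent. Then $\partial\Delta^{(j)}$ represents $u^{(j)}$.

Regard $\Sigma$ as $\partial(S^1\times B^3)$. Push the interiors of the $D^{(i)}$ into $S^1\times B^3$ and remove open tubular neighborhoods of them; this amounts to adding $r$ one-handles. Then attach $2$-handles along the $\partial\Delta^{(j)}$, framed by the disks $\Delta^{(j)}$. Call the result $X$. Let $X'$ be obtained in the same way with the two families of disks exchanged. Both $\partial X$ and $\partial X'$ are the result of surgery on the link $\bigcup\partial D^{(i)}\cup\bigcup\partial\Delta^{(j)}$ with the framings given by the disks.

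The manifold $X$ is homotopy equivalent to the $2$-complex of the presentation $\langle t,u^{(1)},\dots,u^{(r)}\mid u^{(1)},\dots,u^{(r)}\rangle$, hence to $S^1$. On the other hand $\pi_1(X')=A$. Since $X'$ has no handles of index greater than $2$, the inclusion $\partial X=\partial X'\hookrightarrow X'$ induces an epimorphism $\rho$ onto $A$. Finally, $\pi_1(\partial X)$ is generated by loops in the link exterior. On such a loop, both $\phi\rho$ and the map to $\pi_1(X)$ record its class in $\pi_1(\Sigma)$.
\end{proof}

\subsection{High-dimensional examples}
We raise the dimension by spinning.

\begin{lemma}\label{Lemma: spin}
Let $X$ be a compact orientable $4$-manifold with connected boundary. Let $E\subseteq\partial X$ be a $3$-ball or a solid torus whose inclusion into $X$ is a homotopy equivalence. For each $n>4$ there are a compact orientable $n$-manifold $X^n$ with connected boundary and a homotopy equivalence $X^n\to X$ which carries $\partial X^n$ into $\partial X$ and induces an epimorphism $\pi_1(\partial X^n)\to\pi_1(\partial X)$.
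\end{lemma}
\begin{proof}
Put $k=n-4$ and $X^n=(X\times S^k)\cup_{E\times S^k}(E\times B^{k+1})$. This deformation retracts onto $E\times B^{k+1}$, so projection to the first coordinate is a homotopy equivalence $X^n\to X$. It maps the connected manifold
\[
\partial X^n=(\overline{\partial X\backslash E}\times S^k)\cup(\partial E\times B^{k+1})
\]
onto $\overline{\partial X\backslash E}$, and this map has a section. By general position, $\pi_1(\overline{\partial X\backslash E})\to\pi_1(\partial X)$ is onto.
\end{proof}

To finish the proof of Proposition \ref{Prop: circle}, apply the lemma to the $4$-dimensional example, with $E$ a tubular neighborhood in $\partial X$ of a curve generating $\pi_1(X)$. We also obtain the following.

\begin{corollary}\label{Cor: Mazur}
For each $n\geq4$ there is a compact contractible $n$-manifold $C$ such that a subgroup of finite index in $\pi_1(\partial C)$ maps onto $\ZZ$.
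\end{corollary}
\begin{proof}
The Brieskorn sphere $\Sigma(2,5,7)$ bounds a smooth contractible $4$-manifold \cite{AK79}. Its fundamental group maps onto the hyperbolic $(2,5,7)$ triangle group, which contains a closed orientable surface group with finite index. For $n>4$ apply Lemma \ref{Lemma: spin} with $E$ a ball.
\end{proof}

\section{$\cZ$-compactifiable but not pseudo-collarable universal covers}\label{Section: one}

Fix $n\geq4$. We first study a contractible manifold $V$ with noncompact boundary, and afterwards identify $\inte V$ with a universal cover.

\subsection{The manifold $V$}\label{subsection: V}
Higman's group
\[
\Gamma_0=\langle g^{(1)},\dots,g^{(4)}\mid g^{(j+1)}=[g^{(j+1)},g^{(j)}],\ j\in\ZZ/4\rangle
\]
has generators of infinite order \cite{Hig51}. In this section we use the admissible presentation
\[
A=\big\langle t,a,g^{(1)},\dots,g^{(4)}\ \big|\ a_0=[a_0,a_{-1}g^{(1)}_{-1}],\ \ g^{(j+1)}_0=[g^{(j+1)}_0,g^{(j)}_0],\ j\in\ZZ/4\big\rangle .
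\]
Let $P=\ker\phi$. For $c\geq0$, let $\Gamma_c$ be the quotient of $P$ in which we kill all $g^{(j)}_k$ with $k\neq0$ and all $a_k$ with $k\notin\{1,\dots,c\}$. For $c=0$ this is Higman's group. In general $\Gamma_c$ is obtained from $\Gamma_0$ by adding generators $a_1,\dots,a_c$ and relations
\[
a_1=[a_1,g^{(1)}],\quad a_2=[a_2,a_1],\quad\dots,\quad a_c=[a_c,a_{c-1}].
\]
Let $q_c:\Gamma_c\to\Gamma_0$ be the quotient map. The next lemma is a variant of the computation in \cite{GT03}.

\begin{lemma}\label{Lemma: hypoabelian}
For $c\geq1$, the element $a_c$ has infinite order in $\Gamma_c$, and $\ker q_c$ is hypoabelian.
\end{lemma}
\begin{proof}
Let $BS=\langle a_c,b\mid b^{-1}a_cb=a_c^2\rangle=\ZZ[\frac12]\rtimes\langle b\rangle$. By induction $\Gamma_c$ is an amalgamated product $\Gamma_{c-1}\ast_{\ZZ}BS$, in which $b$ is identified with $a_{c-1}$ (with $g^{(1)}$ if $c=1$). So $a_c$ has infinite order.

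The kernel of the retraction $\Gamma_c\to\Gamma_{c-1}$ meets each conjugate of $\Gamma_{c-1}$ trivially, and meets each conjugate of $BS$ in a copy of $\ZZ[\frac12]$. Any subgroup of this kernel therefore acts on the Bass--Serre tree with trivial edge stabilizers and abelian vertex stabilizers. It is thus a free product of abelian groups, and is perfect only if trivial. By induction, a perfect subgroup of $\ker q_c$ has trivial image in $\Gamma_{c-1}$, so it is trivial.
\end{proof}

Take $X$ and $\rho$ from Proposition \ref{Prop: circle}. The universal cover $\tX$ is contractible and has connected boundary. Let $T$ generate the deck group, and let $p:\tX\to\RR$ be a lift of a homotopy equivalence $X\to S^1=\RR/\ZZ$ inducing the given identification $\pi_1(X)=\ZZ$, with $pT=p+1$.

Triangulate $\partial X$ and represent $\rho$ by a cocycle $\alpha$. That is, $\alpha$ assigns elements of $A$ to oriented edges, the product around each triangle is $1$, and the product along a based edge loop is its image under $\rho$. Lift $\alpha$ to $\partial\tX$. There is an integer-valued function $\ell$ on the vertices of $\partial\tX$, zero at a lift of the basepoint, such that $\ell(w)-\ell(v)=\phi(\alpha(e))$ for each edge $e$ from $v$ to $w$. It satisfies $\ell T=\ell+1$. Put
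\[
\omega(e)=t^{\ell(v)}\alpha(e)t^{-\ell(w)}\in P .
\]
Then $\omega$ is a cocycle representing the epimorphism $\rho:\pi_1(\partial\tX)\to P$, and
\begin{equation}\label{eq: shift}
\omega(Te)=t\,\omega(e)\,t^{-1}.
\end{equation}
There are finitely many $T$-orbits of edges. So there is a constant $d$ such that every $\omega(e)$ is a word in letters $a_k$, $g^{(j)}_k$ with $|k-\ell(v)|\leq d$.

Let $S_c\subseteq\partial\tX$ be the union of the closed simplices having a vertex $v$ with $-d\leq\ell(v)\leq c+d$. This set is compact, and the image of $\omega$ in $\Gamma_c$ is trivial on the edges of every simplex not contained in $S_c$. After ordering the vertices, this $\Gamma_c$-valued cocycle defines a simplicial map
\[
f_c:\partial\tX\to B\Gamma_c
\]
to the nerve of $\Gamma_c$. The map $f_c$ sends the complement of $S_c$ to the basepoint, and $Bq_c\circ f_c=f_0$.

The function $p$ is bounded below on $\bigcup_cS_c$. So we can fix pairwise disjoint PL $(n-1)$-balls $B_1,B_2,\dots$ in $\partial\tX$, missing every $S_c$, with $\max p|_{B_i}\to-\infty$. Let $V$ be any manifold obtained from $X_0=\tX$ by attaching further copies $X_1,X_2,\dots$ of $\tX$, where $X_i$ is attached by a PL homeomorphism from a ball in $\partial X_i$ onto $B_i$. Each $X_i$ with $i\geq1$ is contractible and so deformation retracts onto $B_i$. In particular $V$ is contractible.

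\subsection{$\cZ$-compactification of $\inte V$}

\begin{proposition}\label{Prop: V compactifiable}
The open manifold $\inte V$ is $\cZ$-compactifiable.
\end{proposition}
\begin{proof}
The identity of $X$ is homotopic to a composite $X\to S^1\to X$. Lifting, we get a homotopy from the identity of $\tX$ to a composite $\tX\xrightarrow{p}\RR\to\tX$ which changes the value of $p$ by at most some constant $d'$. Since rays are contractible, $p^{-1}(-\infty,s-d']$ is null-homotopic in $p^{-1}(-\infty,s]$, and $p^{-1}[s+d',\infty)$ is null-homotopic in $p^{-1}[s,\infty)$, for every $s$.

Let $\widehat V$ be the Freudenthal compactification of $V$. It is obtained by adding the two ends of each $X_i$, and it has dimension $n$ by the countable sum theorem. Every end other than the negative end of $X_0$ has a neighborhood basis whose intersections with $V$ are sets $p^{-1}(-\infty,s]$ or $p^{-1}[s,\infty)$ in a single $X_i$. For the negative end of $X_0$ we use instead the union of $p^{-1}(-\infty,s]\subseteq X_0$ with all those $X_i$ for which $B_i\subseteq p^{-1}(-\infty,s]$. This set deformation retracts onto $p^{-1}(-\infty,s]$. In all cases, an open neighborhood $U$ of an end contains a neighborhood $U'$ such that $U'\cap V$ is null-homotopic in $U\cap V$. Then $U'\cap\inte V$ is null-homotopic in $U\cap\inte V$.

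The same statement holds at the points of $\partial V$, which have half-ball neighborhoods. Now apply Lemma \ref{Lemma: BM} with $Z=\widehat V\backslash\inte V$.
\end{proof}

\subsection{The fundamental group at infinity of $\inte V$}

\begin{proposition}\label{Prop: V not pseudo}
The open manifold $M=\inte V$ is not pseudo-collarable.
\end{proposition}
\begin{proof}
Fix a closed collar $\partial\tX\times[0,1]$ on $\partial\tX=\partial\tX\times\{0\}$ in $X_0$, and let $K_c=S_c\times\{1\}$, a compact subset of $M$. Define
\[
F_c:V\backslash K_c\to B\Gamma_c
\]
by $F_c(x,s)=f_c(x)$ on $\partial\tX\times[0,1)$, sending all other points to the basepoint. This map is continuous because $f_c$ is constant off the closed set $S_c$, which misses the balls $B_i$. We have $K_0\subseteq K_c$, and $Bq_c\circ F_c=F_0$ on $V\backslash K_c$.

Suppose that $M$ is pseudo-collarable. Choose a homotopy collar $N$ disjoint from $K_0$, and let $L$ be the compact set $M\backslash\inte N$. Let $\gamma$ be an edge loop in $\partial\tX$ along which the product of $\omega$ is $a_0$. It bounds a singular disk $\delta$ in $\tX$. Choose $c\geq1$ so large that $T^c\delta$ misses $L$ and all the $B_i$. Then $T^c\gamma$ lies in $\partial V$ and is null-homotopic in $V\backslash L$. By (\ref{eq: shift}), $F_c$ sends $T^c\gamma$ to a loop representing $a_c$.

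Next choose a homotopy collar $N'\subseteq\inte N$ disjoint from $K_c$, and let $L'=M\backslash\inte N'$. The inclusions of $\inte N$ into $N$ and into $V\backslash L$ are homotopy equivalences, and likewise for $N'$. So by Lemma \ref{Lemma: perfect} the group
\[
\Pi=\ker\big(\pi_1(V\backslash L')\to\pi_1(V\backslash L)\big)
\]
is perfect. We base it at a point of $T^c\gamma$, so that it contains the class of $T^c\gamma$. The map $Bq_c\circ F_c$ on $V\backslash L'$ extends over $V\backslash L$, namely by $F_0$. Hence $(F_c)_*(\Pi)$ is a perfect subgroup of $\ker q_c$. It contains $a_c$, and this contradicts Lemma \ref{Lemma: hypoabelian}.
\end{proof}

\subsection{Passing to a closed manifold}
We recall the reflection group trick; see \cite{Dav83} and \cite[Section 11.1]{Dav08}. Take a flag PL triangulation of $\partial X$, and let $W$ be the associated right-angled Coxeter group. Reflecting $X$ in the cells dual to the vertices gives a manifold $\mathcal U(W,X)$. Its quotient $Y$ by a torsion-free subgroup of finite index in $W$ is a closed aspherical PL $n$-manifold. The universal cover of $Y$ is $\widetilde Y=\mathcal U(\widetilde W,\tX)$, where $\widetilde W$ is the right-angled Coxeter group of the lifted triangulation of $\partial\tX$. Thus $\widetilde Y$ is a locally finite union of chambers $w\tX$, $w\in\widetilde W$.

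Each element of the countable group $\widetilde W$ has finitely many predecessors in the weak order. So we may list the elements as $w_0=1,w_1,w_2,\dots$ with every element after its predecessors. Put $X_i=w_i\tX$ and $U_i=X_0\cup\dots\cup X_i$. Then $D_i=X_i\cap U_{i-1}$ is the union of the mirrors of $X_i$ indexed by the generators $s$ for which $w_is$ is shorter than $w_i$ (see \cite[Section 8.1]{Dav08}). These generators span a simplex, and the union of their dual cells is a regular neighborhood of that simplex. So $D_i$ is a PL $(n-1)$-ball, and $U_i$ is a boundary connected sum of $U_{i-1}$ and $X_i$. In particular $\partial U_i$ is connected. Also $\widetilde Y=\bigcup_i\inte U_i$.

For compact chambers the following is an observation of Ancel and Siebenmann \cite{AS85}; see also \cite{Gui16}.

\begin{proposition}\label{Prop: AS}
For a suitable choice of the attaching maps in \S\ref{subsection: V}, $\inte V$ is homeomorphic to $\widetilde Y$.
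\end{proposition}
\begin{proof}
We construct manifolds $V_i=V_{i-1}\cup_{B_i}X_i$ and PL homeomorphisms $h_i:V_i\to U_i$ by induction, starting with $V_0=X_0$ and $h_0=\operatorname{id}$. Once $V_j$ is constructed, fix increasing sequences of compact sets $(K_{j,i})_i$ and $(L_{j,i})_i$ whose interiors exhaust $\inte V_j$ and $\inte U_j$, respectively.

Suppose that $h_{i-1}$ is given. The balls $h_{i-1}(B_i)$ and $D_i$ lie in the connected manifold $\partial U_{i-1}$. By the disk theorem \cite{RS72}, a compactly supported PL isotopy of $\partial U_{i-1}$ carries the first onto the second. Extending this isotopy over a thin collar, we get a PL self-homeomorphism $e_i$ of $U_{i-1}$ with $e_ih_{i-1}(B_i)=D_i$, which is the identity on the compact set
\[
\bigcup_{j<i}\big(h_{i-1}(K_{j,i})\cup L_{j,i}\big)\subseteq\inte U_{i-1}.
\]
Form $V_i$ by attaching $X_i$ to $V_{i-1}$ along $(e_ih_{i-1})^{-1}:D_i\to B_i$. Let $h_i$ be $e_ih_{i-1}$ on $V_{i-1}$ and the identity on $X_i$.

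For $j<i$ we have $h_i=h_{i-1}$ on $K_{j,i}$ and $h_i^{-1}=h_{i-1}^{-1}$ on $L_{j,i}$. So the maps $h_i$ stabilize near each point of $\inte V=\bigcup\inte V_i$, and their inverses stabilize near each point of $\widetilde Y$. The limits are mutually inverse homeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: main one}]
The manifold $Y$ is closed and aspherical. Its universal cover has the required properties by Propositions \ref{Prop: V compactifiable}, \ref{Prop: V not pseudo} and \ref{Prop: AS}.
\end{proof}

\section{Pseudo-collarable but not $\cZ$-compactifiable manifolds}\label{Section: two}

\subsection{A slowly contracting endomorphism}
From now on $A$ denotes the group with admissible presentation
\[
A=\langle t,y\mid y_0=[y_2,y_3]\rangle,
\]
and $\theta(g)=t^{-1}gt$, so that $\theta(y_k)=y_{k-1}$. On the free group $F$ with basis $y_1,y_2,y_3$, the formulas
\[
\theta(y_3)=y_2,\qquad\theta(y_2)=y_1,\qquad\theta(y_1)=[y_2,y_3]
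\]
define an injective endomorphism, since its image is freely generated by $y_1$, $y_2$ and $y_3^{-1}y_2y_3$. The group $A$ is the corresponding ascending HNN-extension. So $F$ embeds in $A$ as the subgroup generated by the $y_k$ with $k\leq3$. Note that
\begin{equation}\label{eq: contracting}
\theta^3(F)=\langle y_{-2},y_{-1},y_0\rangle\subseteq[F,F].
\end{equation}
However, no nontrivial subgroup is pushed into its commutator subgroup in a single step.

\begin{lemma}\label{Lemma: slow}
If $H\leq F$ and $\theta(H)\subseteq[H,H]$, then $H$ is trivial.
\end{lemma}
\begin{proof}
Let $|\cdot|$ be word length in $F$, and put $l_k=|y_{3-k}|$. Then $l_0=l_1=l_2=1$ and $l_k\leq2l_{k-2}+2l_{k-3}$. Since $2(1.8)+2<(1.8)^3$, we get $l_k\leq(1.8)^k$. Hence $|\theta^k(g)|\leq(1.8)^{k+2}|g|$ for all $g\in F$ and $k\geq0$.

A nontrivial element of $\gamma_NF$ has length at least $N$. Indeed, the Magnus expansion of a reduced word $x_1^{e_1}\cdots x_l^{e_l}$ with $l$ syllables has the nonzero coefficient $e_1\cdots e_l$ on a monomial of degree $l$, so that $l\geq N$.

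The hypothesis gives $\theta^k(H)\subseteq D^kH\subseteq\gamma_{2^k}F$ by induction on $k$. If $1\neq g\in H$, it follows that $2^k\leq(1.8)^{k+2}|g|$ for every $k$, which is absurd.
\end{proof}

Let
\[
\Lambda_m=\big\langle t,y^{(1)},\dots,y^{(m)}\ \big|\ y^{(j)}_0=[y^{(j)}_2,y^{(j)}_3],\ 1\leq j\leq m\big\rangle
\]
be the amalgam of $m$ copies of $A$ over $\langle t\rangle$. We keep the notation $\phi:\Lambda_m\to\ZZ$ and $\theta(g)=t^{-1}gt$. The kernel $\mathbf P$ of $\phi$ is the free product of $m$ copies of the kernel of $A\to\ZZ$. It contains the free group
\[
\mathbf F=\langle y^{(j)}_k: k\leq3,\ 1\leq j\leq m\rangle=F_1\ast\dots\ast F_m,
\]
where $F_j$ is the $j$th copy of $F$.

\begin{lemma}\label{Lemma: lower bound}
Let $H\leq\mathbf P$ satisfy $\theta(H)\subseteq H$ and $\theta^c(\mathbf F)\subseteq H\subseteq\theta^{-c}(\mathbf F)$ for some $c\geq0$. Let $\xi$ be the endomorphism of $\mathcal H=H_1(H;\QQ)$ induced by $\theta$. Then
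\[
\dim_\QQ(\ker\xi\cap\xi\mathcal H)\geq m.
\]
\end{lemma}
\begin{proof}
Replacing $H$ by $\theta^c(H)$, we may assume that $\theta^{2c}(\mathbf F)\subseteq H\subseteq\mathbf F$. Put $H^j=H\cap F_j$. This is a nontrivial free group with $\theta(H^j)\subseteq H^j$. By the Kurosh subgroup theorem, $H$ has a free product decomposition in which $H$-conjugates of $H^1,\dots,H^m$ occur as distinct factors. So the spaces $\mathcal H^j=H_1(H^j;\QQ)$ are independent $\xi$-invariant subspaces of $\mathcal H$.

By (\ref{eq: contracting}), $\theta^{2c+3}(H^j)\subseteq\theta^{2c}([F_j,F_j])\subseteq[H^j,H^j]$, so $\xi$ is nilpotent on $\mathcal H^j$. It is nonzero there by Lemma \ref{Lemma: slow}, because the abelianization of $H^j$ is torsion-free. The kernel and image of a nonzero nilpotent operator intersect nontrivially. Thus each $\mathcal H^j$ contributes at least $1$ to the dimension.
\end{proof}

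\subsection{An obstruction to $\cZ$-compactification}

\begin{proposition}\label{Prop: obstruction}
Let $N$ be a connected orientable manifold with compact boundary. Let $N_1\supseteq N_2\supseteq\cdots$ be a cofinal sequence of connected clean neighborhoods of infinity, with all maps $\pi_1(N_{m+1})\to\pi_1(N_m)$ surjective. Let $\psi:\pi_1(N)\to\ZZ$ be a homomorphism. Suppose that for every $m$ there is an epimorphism $\rho_m:\pi_1(N_m)\to\Lambda_m$ such that $\phi\rho_m$ is the restriction of $\psi$. Then $N$ has no $\cZ$-compactification.
\end{proposition}
\begin{proof}
Suppose that $\hN=N\sqcup Z$ is one. Put $\hN_m=N_m\sqcup Z$. Then $\pi_1(\hN_m)=\pi_1(N_m)$, and $Z=\bigcap\hN_m$ is connected. By Lemma \ref{Lemma: clc}, $Z$ is locally path connected. Fix $z_0\in Z$ and a map $\hN\to\RR/\ZZ$ inducing $\psi$. Pulling back $\RR\to\RR/\ZZ$ to $Z$, we obtain an infinite cyclic covering $\widetilde Z\to Z$, a generator $T$ of its deck group, and a map $f:\widetilde Z\to\RR$ with $fT=f+1$. Let $\tilde z_0$ lie over $z_0$.

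\medskip
\noindent\emph{Step 1: a number $b$ that does not depend on $m$.}
By Lemma \ref{Lemma: clc}, $Z$ has a finite open cover $\mathcal O$ such that each $O\in\mathcal O$ lies in a path connected open set $O^+$ with two properties:
\begin{enumerate}[(i)]
\item the image of $O^+$ in $\RR/\ZZ$ lies in an arc of length $1/2$;
\item the restriction $\check H^1(O^+;\QQ)\to\check H^1(O;\QQ)$ is zero.
\end{enumerate}
By (i), $O^+$ is evenly covered. Choose a finite cover $\mathcal U$ of $Z$ by path connected open sets, so fine that the union of any two intersecting members (equal or not) lies in a member of $\mathcal O$. Let $b$ be the number of unordered pairs of distinct intersecting members of $\mathcal U$.

Let $\Theta$ be the graph whose vertices are the sheets over members of $\mathcal U$, with an edge joining each pair of distinct sheets that intersect. It has $b$ orbits of edges under $T$. Choose a $T$-equivariant map $\Theta\to\widetilde Z$ that sends each vertex into its sheet and each edge into the union of its two sheets.

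\medskip
\noindent\emph{Step 2: a subgroup $H$ of $\Lambda_m$.}
Fix $m>b$, and let $\rho:\pi_1(Z,z_0)\to\Lambda_m$ be the restriction of $\rho_m$. We claim that $\rho$ is onto. The covering of $\hN_m$ corresponding to $\rho_m^{-1}(\operatorname{im}\rho)$ has a section over $Z$, by the lifting criterion. This section extends to a neighborhood of $Z$, and hence over $\hN_l$ for some $l\geq m$. Since $\pi_1(\hN_l)\to\pi_1(\hN_m)$ is onto, the covering is trivial, which proves the claim. Consequently $\rho$ maps $\pi_1(\widetilde Z,\tilde z_0)$ onto $\mathbf P$.

Choose a loop in $Z$ that $\rho$ sends to $t$, and lift it to a path $\lambda$ from $\tilde z_0$ to $T\tilde z_0$. Choose $s$ greater than the maximum of $f$ on $\lambda$, and let $\Omega$ be the path component of $\tilde z_0$ in $f^{-1}(-\infty,s)$. It is open in $\widetilde Z$. The path $T^{-1}\lambda$ lies in $\Omega$, so $T^{-1}\Omega\subseteq\Omega$. Define
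\[
H=\rho(\pi_1(\Omega,\tilde z_0))\leq\mathbf P.
\]
If we change basepoints along $T^{-1}\lambda$, then $\rho$ carries the endomorphism of $\pi_1(\Omega)$ induced by $T^{-1}$ to $\theta$. In particular $\theta(H)\subseteq H$.

Every loop in $\widetilde Z$ based at $\tilde z_0$ is moved into $\Omega$ by all high powers of $T^{-1}$. Since $\mathbf F$ is finitely generated, $\theta^c(\mathbf F)\subseteq H$ for all large $c$.

For the reverse inclusion, let $K$ be a $K(\Lambda_m,1)$ complex with one vertex and with edges $t,y^{(1)},\dots,y^{(m)}$. As $\hN_m$ has the homotopy type of a CW complex, $\rho_m$ is induced by a based map $\hN_m\to K$. Restrict it to $g:Z\to K$. The infinite cyclic cover of $K$ has vertices $v_k$, $k\in\ZZ$, and the edges $y^{(j)}$ lift at $v_k$ to loops representing $y^{(j)}_k$. The set $\Omega$ lies in the union of the translates $T^{-k}Q$, $k\geq0$, of a compact set $Q\subseteq\widetilde Z$. So the equivariant lift of $g$ carries $\Omega$ into a subcomplex whose vertices $v_k$ have $k$ bounded above. By cellular approximation, $H$ is contained in a subgroup generated by elements $y^{(j)}_k$ with $k$ bounded above. That is, $H\subseteq\theta^{-c}(\mathbf F)$ for all large $c$.

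Lemma \ref{Lemma: lower bound} now applies. With $\mathcal H=H_1(H;\QQ)$ it gives
\begin{equation}\label{eq: lower}
\dim_\QQ(\ker\xi\cap\xi\mathcal H)\geq m.
\end{equation}

\medskip
\noindent\emph{Step 3: the upper bound.}
Let $K_H$ be the covering of $K$ with fundamental group $H$. The composite $\Omega\to Z\to K$ lifts to $K_H$. The lift induces a surjection $\rho_*:H_1(\Omega;\QQ)\to\mathcal H$ with $\rho_*T^{-1}_*=\xi\rho_*$. Therefore $\xi\mathcal H$ is spanned by the images of loops in $T^{-1}\Omega$.

Call a loop \emph{small} if, for some $O\in\mathcal O$, it lies over $O$ in a sheet over $O^+$ that is contained in $\Omega$. Small loops are killed by $\rho_*$. Indeed, every linear functional on $\mathcal H$ is a class in $H^1(K_H;\QQ)=\check H^1(K_H;\QQ)$. It pulls back to a \v{C}ech class on the sheet over $O^+$, and by (ii) this class vanishes on the part of the sheet lying over $O$.

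Let $\Theta^-\subseteq\Theta$ be the full subgraph on those vertices whose sheets meet $T^{-1}\Omega$. Then $T^{-1}\Theta^-\subseteq\Theta^-$. Consider a vertex or an edge of $\Theta^-$. Its one or two sheets lie over some $O\in\mathcal O$, inside a single sheet over $O^+$. This last sheet is path connected and meets $T^{-1}\Omega\subseteq\Omega\cap f^{-1}(-\infty,s-1)$, so by (i) it lies in $\Omega$. Hence $\Theta^-$ maps into $\Omega$, and every loop in the union of the sheets of a vertex or edge of $\Theta^-$ is small.

Subdivide a loop in $T^{-1}\Omega$ into arcs, each lying in a sheet over a member of $\mathcal U$. These sheets are vertices of $\Theta^-$, and consecutive ones are equal or adjacent. Join the endpoints of each arc, within its sheet, to the image of the corresponding vertex. This expresses the loop, in $H_1(\Omega;\QQ)$, as the image of a cycle of $\Theta^-$ plus a sum of small loops. We conclude that
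\[
\xi\mathcal H\subseteq\mathcal H':=\operatorname{im}\big(H_1(\Theta^-;\QQ)\to\mathcal H\big).
\]

Let $\xi$ act on the chains of $\Theta^-$ by $T^{-1}$. Since $f$ is bounded above on $\Theta^-$, each orbit of edges of $\Theta$ meets $\Theta^-$ either in the empty set or in a set $\{T^{-k}e:k\geq0\}$. So $C_1(\Theta^-;\QQ)$ is a free $\QQ[\xi]$-module of rank at most $b$. Over the principal ideal domain $\QQ[\xi]$, the property of being generated by at most $b$ elements passes to submodules and quotients. It thus passes in turn to $H_1(\Theta^-;\QQ)$, to $\mathcal H'$, and to $\ker\xi\cap\xi\mathcal H$. On the last module $\xi$ acts as zero, so its dimension over $\QQ$ is at most $b$. Since $m>b$, this contradicts (\ref{eq: lower}).
\end{proof}

\subsection{The pseudo-collar}

\begin{proof}[Proof of Theorem \ref{Th: main two}]
Let $C$ be as in Corollary \ref{Cor: Mazur}, and put $\Sigma_0=\partial C$ and $G=\pi_1(\Sigma_0)$. Choose a subgroup $G'\leq G$ of finite index, an epimorphism $\psi:G'\to\ZZ$, and $x\in G'$ with $\psi(x)=1$. Define
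\[
G_0=G,\qquad G_m=G\ast_{x=t}\Lambda_m=G_{m-1}\ast_{x=t}A .
\]
Killing the generators $y^{(j)}$ gives a retraction $G_m\to G$. Let $X$ and $\rho:\pi_1(\partial X)\to A$ be given by Proposition \ref{Prop: circle}.

We construct compact orientable cobordisms $(W_m,\Sigma_{m-1},\Sigma_m)$ between connected manifolds, together with epimorphisms $\eta_m:\pi_1(\Sigma_m)\to G_m$, starting with $\eta_0=\operatorname{id}$. Suppose that $\Sigma_{m-1}$ and $\eta_{m-1}$ are given. Choose a copy $E$ of $S^1\times B^{n-2}$ in $\Sigma_{m-1}$ such that a longitude $S^1\times\{\mathrm{pt}\}\subseteq\partial E$ passes through the basepoint and is sent to $x$ by $\eta_{m-1}$. In the same way choose $E'\subseteq\partial X$ with longitude sent to $t$ by $\rho$. This is possible because both manifolds are orientable of dimension at least $3$. Identify $E\times\{1\}$ with $E'$, matching the oriented longitudes and the basepoints, and put
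\[
W_m=(\Sigma_{m-1}\times[0,1])\cup_EX,\qquad \partial W_m=\Sigma_{m-1}\sqcup\Sigma_m,
\]
where $\Sigma_{m-1}=\Sigma_{m-1}\times\{0\}$. The inclusion $E'\hookrightarrow X$ is a homotopy equivalence, and it is simple since $\operatorname{Wh}(\ZZ)=0$. By the sum theorem, $\Sigma_{m-1}\hookrightarrow W_m$ is a simple homotopy equivalence.

Let $J=(\Sigma_{m-1}\times\{1\})\cup_E\partial X$. By van Kampen's theorem, $\eta_{m-1}$ and $\rho$ combine to give an epimorphism $\pi_1(J)\to G_m$. The space $J$ is obtained from $\Sigma_m$ by attaching $E$ along its boundary, that is, by attaching cells of dimensions $n-2\geq2$ and $n-1$. So $\Sigma_m$ is connected and $\pi_1(\Sigma_m)\to\pi_1(J)$ is onto. Let $\eta_m$ be the composite.

Now define
\[
M=C\cup W_1\cup W_2\cup\cdots,\qquad N_m=W_{m+1}\cup W_{m+2}\cup\cdots .
\]
Each $N_m$ deformation retracts onto $\partial N_m=\Sigma_m$, and $M$ deformation retracts onto $C$. So $M$ is contractible and pseudo-collarable. By the discussion after Lemma \ref{Lemma: perfect}, it satisfies Conditions (\ref{tame}), (\ref{wall}) and (\ref{torsion}).

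It remains to rule out a $\cZ$-compactification. View $\eta_m$ as defined on $\pi_1(N_m)$. The retraction $W_m\to\Sigma_{m-1}$ sends $\gamma\in\pi_1(\partial X)$ to the $\phi\rho(\gamma)$-th power of the longitude of $E$. By induction on $m$, it follows that
\[
\pi_1(N_m)\xrightarrow{\ \eta_m\ }G_m\longrightarrow G=\pi_1(N_0)
\]
is the homomorphism induced by inclusion. Let $N'\to N_0$ be the finite covering corresponding to $G'$, and let $N'_m$ be the preimage of $N_m$. By Lemma \ref{Lemma: perfect}, each $N'_m$ is connected and each map $\pi_1(N'_{m+1})\to\pi_1(N'_m)$ is onto. Moreover $\eta_m$ maps $\pi_1(N_m')$ onto the preimage $G'_m$ of $G'$ in $G_m$.

By Bass--Serre theory, the kernel of $G_m\to G$ is the free product of the subgroups $g\mathbf Pg^{-1}$, one for each coset $g\langle x\rangle\in G/\langle x\rangle$. The group $G_m'$ is the semidirect product of this kernel with $G'$. Define $G'_m\to\Lambda_m$ by sending $g\in G'$ to $t^{\psi(g)}$ and, for $u\in\mathbf P$ and $g\in G$, by
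\[
gug^{-1}\longmapsto
\begin{cases}
t^{\psi(g)}ut^{-\psi(g)}&\text{if }g\in G',\\
1&\text{if }g\notin G'.
\end{cases}
\]
This does not depend on the choice of $g$ in its coset, because $x\in G'$, $\psi(x)=1$ and $x=t$ in $G_m$. It is compatible with conjugation by $G'$, so it defines a homomorphism, which is clearly onto. Composing with $\eta_m$, we obtain epimorphisms $\rho_m:\pi_1(N'_m)\to\Lambda_m$ such that $\phi\rho_m$ is the restriction of $\psi:\pi_1(N')=G'\to\ZZ$.

By Proposition \ref{Prop: obstruction}, $N'$ is not $\cZ$-compactifiable. By Lemma \ref{Lemma: inherit}, neither is $M$.
\end{proof}

\begin{remark}
The hypotheses of Proposition \ref{Prop: obstruction} survive products with closed connected orientable manifolds. So no such product of $M$ has a $\cZ$-compactification. By contrast, $M\times[0,1]$ has one when $n\geq5$, by \cite[Thm.~1.2]{GG20}. The interval factor in that theorem therefore cannot be removed.
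\end{remark}

\begin{thebibliography}{Gui16}

\bibitem[AF15]{AF15} K. A. Adiprasito and L. Funar, \emph{CAT(0) metrics on contractible manifolds}, arXiv:1512.06403.

\bibitem[AG99]{AG99} F. D. Ancel and C. R. Guilbault, \emph{$\cZ$-compactifications of open manifolds}, Topology \textbf{38} (1999), 1265--1280.

\bibitem[AK79]{AK79} S. Akbulut and R. Kirby, \emph{Mazur manifolds}, Michigan Math. J. \textbf{26} (1979), 259--284.

\bibitem[AS85]{AS85} F. D. Ancel and L. C. Siebenmann, \emph{The construction of homogeneous homology manifolds}, Abstracts Amer. Math. Soc. \textbf{6} (1985), abstract 816-57-72.

\bibitem[BM91]{BM91} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem[CS76]{CS76} T. A. Chapman and L. C. Siebenmann, \emph{Finding a boundary for a Hilbert cube manifold}, Acta Math. \textbf{137} (1976), 171--208.

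\bibitem[Dav83]{Dav83} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. (2) \textbf{117} (1983), 293--324.

\bibitem[Dav08]{Dav08} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DT94]{DT94} R. J. Daverman and F. C. Tinsley, \emph{A controlled plus construction for crumpled laminations}, Trans. Amer. Math. Soc. \textbf{342} (1994), 807--826.

\bibitem[GG20]{GG20} S. Gu and C. R. Guilbault, \emph{Compactifications of manifolds with boundary}, J. Topol. Anal. \textbf{12} (2020), 1073--1101.

\bibitem[GT03]{GT03} C. R. Guilbault and F. C. Tinsley, \emph{Manifolds with non-stable fundamental groups at infinity, II}, Geom. Topol. \textbf{7} (2003), 255--286.

\bibitem[GT06]{GT06} C. R. Guilbault and F. C. Tinsley, \emph{Manifolds with non-stable fundamental groups at infinity, III}, Geom. Topol. \textbf{10} (2006), 541--556.

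\bibitem[Gu20]{Gu20} S. Gu, \emph{Characterization of pseudo-collarable manifolds with boundary}, Michigan Math. J. \textbf{69} (2020), 733--750.

\bibitem[Gu22]{Gu22} S. Gu, \emph{$\cZ$-compactifiable manifolds which are not pseudocollarable}, Algebr. Geom. Topol. \textbf{22} (2022), 3459--3484.

\bibitem[Gu26]{Gu26} S. Gu, \emph{On $\cZ$-compactifiability of manifolds}, arXiv:2312.02527, version of August 24, 2026.

\bibitem[Gui00]{Gui00} C. R. Guilbault, \emph{Manifolds with non-stable fundamental groups at infinity}, Geom. Topol. \textbf{4} (2000), 537--579.

\bibitem[Gui01]{Gui01} C. R. Guilbault, \emph{A non-$\cZ$-compactifiable polyhedron whose product with the Hilbert cube is $\cZ$-compactifiable}, Fund. Math. \textbf{168} (2001), 165--197.

\bibitem[Gui16]{Gui16} C. R. Guilbault, \emph{Ends, shapes, and boundaries in manifold topology and geometric group theory}, Topology and geometric group theory, Springer Proc. Math. Stat., vol. 184, Springer, 2016, pp. 45--125.

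\bibitem[Hig51]{Hig51} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem[Lic03]{Lic03} W. B. R. Lickorish, \emph{Knotted contractible $4$-manifolds in the $4$-sphere}, Pacific J. Math. \textbf{208} (2003), 283--290.

\bibitem[Lic04]{Lic04} W. B. R. Lickorish, \emph{Splittings of $S^4$}, Bol. Soc. Mat. Mexicana \textbf{10} (2004), Special Issue, 305--312.

\bibitem[O'B83]{O'B83} G. O'Brien, \emph{The missing boundary problem for smooth manifolds of dimension greater than or equal to six}, Topology Appl. \textbf{16} (1983), 303--324.

\bibitem[RS72]{RS72} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Sie65]{Sie65} L. C. Siebenmann, \emph{The obstruction to finding a boundary for an open manifold of dimension greater than five}, Ph.D. thesis, Princeton University, 1965.

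\bibitem[Spa66]{Spa66} E. H. Spanier, \emph{Algebraic topology}, McGraw-Hill, 1966.

\bibitem[Tuc74]{Tuc74} T. W. Tucker, \emph{Non-compact $3$-manifolds and the missing-boundary problem}, Topology \textbf{13} (1974), 267--273.

\end{thebibliography}
\end{document}
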